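\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\tin}{\vartheta_{\mathrm{in}}}
\newcommand{\tk}{\vartheta_\kappa}
\DeclareMathOperator{\Var}{Var}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}

\title[Steady flows in the full Obukhov--Corrsin range]{Anomalous Dissipation and Lack of Selection for Steady Flows\\ in the Full Obukhov--Corrsin Range}
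\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\ge3$ and $\alpha\in(0,1)$ we construct a time-independent, divergence-free velocity field in $C^\alpha(\T^d)$ that realizes the whole supercritical regime of the Obukhov--Corrsin theory. Passive scalars with smooth initial data are bounded in $C^\beta$, uniformly in time and in the diffusivity, for every $\beta$ with $\alpha+2\beta<1$. Every scalar loses three quarters of its variance in each unit of time, whatever the diffusivity. For the same field, the vanishing-diffusivity limit fails to exist for every non-constant bounded initial datum. More generally, for $\gamma\in(0,1]$ the field can be taken smooth outside a set of dimension $d-1+\gamma$, with H\"older bounds for all $\beta<\gamma(1-\alpha)/2$, and this threshold is sharp. The field is built from shear flows placed in the gaps of a Cantor set. The proof shows that each piece of the Cantor set acts on the scalar as a convolution, up to a very small error.
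\end{abstract}

\maketitle

\section{Introduction}

A passive scalar with diffusivity $\kappa>0$, carried by a divergence-free velocity field $u$ on $\T^d=\R^d/\Z^d$, solves
\begin{equation}\label{e:AD}
\partial_t\tk+u\cdot\nabla\tk=\kappa\Delta\tk,\qquad \tk(0,\cdot)=\tin ,
\end{equation}
and obeys the energy balance
\begin{equation}\label{e:balance}
\|\tk(T)\|_{L^2}^2+2\kappa\int_0^T\|\nabla\tk\|_{L^2}^2\,dt=\|\tin\|_{L^2}^2 .
\end{equation}
One speaks of anomalous dissipation when the second term does not vanish as $\kappa\to0$. For $u\in C^\alpha$, the theory of Obukhov and Corrsin \cite{Obu49,Cor51} predicts that this happens while the scalar keeps a regularity of order $(1-\alpha)/2$ uniformly in $\kappa$. A uniform $C^\beta$ bound with $\alpha+2\beta>1$ excludes anomalous dissipation \cite{DEIJ22}, by the commutator estimate of \cite{CET94}.

\medskip

The first examples with uniform H\"older bounds are due to Colombo, Crippa and Sorella \cite[Theorem A]{CCS23}. Given $\alpha+2\beta<1$ and $1/p+2/p^\circ=1$ with $p^\circ\in[2,4]$, they construct a field in $L^p_tC^\alpha_x$ on $\T^2$ and one smooth datum whose solutions are bounded in $L^{p^\circ}_tC^\beta_x$ and dissipate along a sequence $\kappa\to0$. Elgindi and Liss \cite{EL24} treat all smooth data, with bounds in $L^2_tC^\beta_x$. In both works the dissipation takes place at a single time, which rules out bounds that are uniform in time. For $\alpha<1/3$, Armstrong and Vicol \cite{AV25} obtain dissipation continuously in time by iterated homogenization. In that framework Burczak, Sz\'ekelyhidi and Wu \cite{BSW26} prove bounds in $C^0_tC^\beta_x$ for $\alpha+2\beta<1$, again for $\alpha<1/3$ and along one sequence of diffusivities. Hess-Childs and Rowan \cite{HR25a,HR25b} obtain total dissipation of all data, with a Sobolev bound below the predicted exponent.

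All these fields depend on time. The problem of anomalous dissipation for steady fields was raised in \cite{EL24}. Johansson and Sorella \cite{JS23,JS24} give steady examples, while \cite{BBDM26} excludes anomalous dissipation for certain classes of random steady fields. To our knowledge, no steady field was known for which anomalous dissipation coexists with a uniform H\"older bound of any positive order. Our first result reaches the full predicted range (take $\gamma=1$) with one steady field, for all data and all diffusivities.

\begin{maintheorem}[Steady flows in the full Obukhov--Corrsin range]\label{t:A}
Let $d\ge3$, $\alpha\in(0,1)$, $\gamma\in(0,1]$, and set
\[
\beta_*=\frac{\gamma(1-\alpha)}2 .
\]
There is a time-independent, divergence-free field $u\in C^\alpha(\T^d)$, smooth outside a closed set $\Sigma=\T^{d-1}\times\cC$ of Hausdorff dimension $d-1+\gamma$, for which the solutions of \eqref{e:AD} have the following properties.
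\begin{enumerate}
\item[(i)] If $0<\beta<\beta_*$ and $\beta<\beta'\le1$, then
\begin{equation}\label{e:mainreg}
\sup_{\kappa>0}\ \sup_{t\ge0}\ \|\tk(t)\|_{C^\beta(\T^d)}\le C(u,\beta,\beta')\,\|\tin\|_{C^{\beta'}(\T^d)} .
\end{equation}
\item[(ii)] For every mean-zero $\tin\in L^2(\T^d)$, every $\kappa>0$ and every $t\ge0$,
\[
2\kappa\int_t^{t+1}\|\nabla\tk(s)\|_{L^2}^2\,ds\ge\frac34\,\|\tk(t)\|_{L^2}^2 .
\]
\item[(iii)] If $\tin$ is continuous and is not constant on some connected component of $\Sigma$, which is an open and dense condition, then
\[
\liminf_{\kappa\to0}\ \kappa\int_0^T\|\nabla\tk(s)\|_{L^2}^2\,ds>0\qquad\text{for every }T>0 .
\]
\end{enumerate}
\end{maintheorem}

The planar, time-dependent statement \cite[Theorem A]{CCS23} is recovered from intermediate steps of the proof; see Remark~\ref{r:planar}. The threshold $\beta_*$ cannot be raised for any $\gamma$. This is a steady version of the intermittency bound of De Rosa, Drivas, Inversi and Isett \cite[Corollary 5.5]{DDII25}, and we include its short proof.

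\begin{prop}\label{p:sharp}
Let $\alpha,\beta\in(0,1)$, and let $u\in C^\alpha(\T^d)$ be divergence-free and smooth outside a closed set $\Sigma$. Suppose that, along a sequence $\kappa\to0$, the solutions $\tk$ are bounded in $L^\infty((0,1);C^\beta)$ and $\kappa\int_0^1\|\nabla\tk\|_{L^2}^2\,dt\ge c>0$. Then $\dim_H\Sigma\ge d-1+2\beta/(1-\alpha)$.
\end{prop}

Theorem~\ref{t:A} thus shows that this bound is sharp in H\"older spaces for every dimension in $(d-1,d]$. For time-dependent fields, sharpness in certain ranges of the parameters was shown in \cite{HR25b}.

\medskip

In \cite[Theorem B]{CCS23} it is also proved that vanishing diffusivity need not select a solution of the advection equation, for one particular datum. Further examples are in \cite{HT23} for bounded fields, and in \cite[Section 5.5]{AV25} for $\alpha<1/3$ and a large class of data. It is left open in \cite{CCS23} whether, for arbitrary $\alpha<1$, selection can fail for all non-constant data at once. It can, and for the very field of Theorem~\ref{t:A}.

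\begin{maintheorem}[Lack of selection for every datum]\label{t:B}
For the field $u$ constructed in Theorem~\ref{t:A} there are two sequences $\kappa_j',\kappa_j''\to0$ with the following property. For every non-constant $\tin\in L^\infty(\T^d)$, the sequences $\vartheta_{\kappa_j'}$ and $\vartheta_{\kappa_j''}$ have no common weak$^*$ limit point in $L^\infty((0,1)\times\T^d)$.
\end{maintheorem}

The set of limit points of the continuous curve $\kappa\mapsto\tk$ is connected. Every non-constant smooth datum therefore has a continuum of vanishing-diffusivity limits. All of them dissipate the $L^2$ norm and belong to $L^\infty_tC^\beta_x$ for every $\beta<\beta_*$.

We do not address the endpoint $\beta=\beta_*$, or steady fields with $d=2$. Moreover, in contrast with \cite{AV25,BSW26}, the conclusion of (iii) does not hold for all data, since a scalar supported away from $\Sigma$ must first travel there.

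\medskip

Several ingredients of the proof come from earlier work. Alternating shears are used in \cite{DEIJ22,CCS23,EL24}, and the pathwise Lipschitz bound for the stochastic flow of a shear is a key tool in \cite{CCS23}. That each scale supplies an eddy diffusivity to the next, and that an order-reversing recursion for these diffusivities prevents selection, are ideas of \cite{AV25}. Running different scales at disjoint times, nested in a self-similar way, is in the spirit of \cite{HR25a,HR25b}. Turning time into a space variable is a classical device, used in this context in \cite{JS23}. What we add is an arrangement in which the homogenization step reduces to an identity between Fourier multipliers, with no correctors. This gives the sharp H\"older exponent, and it survives the random change of time caused by diffusion along the mean flow.

\medskip

\noindent{\bf Plan of the paper.} Section~\ref{s:heur} describes the mechanism and Section~\ref{s:prelim} collects standard facts. The field is constructed in Section~\ref{s:field}, and the main estimate is proved in Section~\ref{s:block}. From it we deduce Theorem~\ref{t:A}(ii)--(iii) in Section~\ref{s:diss}, Theorem~\ref{t:B} in Section~\ref{s:selection}, and Theorem~\ref{t:A}(i) in Section~\ref{s:reg}, where Proposition~\ref{p:sharp} is also proved.

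\section{Strategy of the proof and heuristics}\label{s:heur}

This section is not used in the proofs. Write $x=(y,z)\in\T^{d-1}\times\T$. Near $\Sigma$ the field has the form $(v(y,z),1)$, so the height $z$ plays the role of time for the horizontal field $v$. The heights are organized in nested intervals, called blocks. A block of level $q$ is meant to act as a convolution at scale $\ell_{q-1}$, where $\ell_q=\ell_{q-1}/M$.

\subsection{The cascade}
A block of level $q$ contains about $N$ shears, of wavelength $\ell_q$ and total displacement $a_q\gg\ell_q$. They are separated by blocks of level $q+1$, which remove the frequencies above $1/(2\ell_q)$. Between two such filters an $\ell_q$-periodic operator is a Fourier multiplier. The shears therefore act as independent random kicks, and the induction closes if $a_q\sqrt N\approx\ell_{q-1}$. It starts at the level where molecular diffusion is itself a filter.

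\subsection{The exponent}
Convolutions do not increase gradients, so at each level only the most recent shear matters. It multiplies gradients by $a_q/\ell_q\approx M/\sqrt N$. The oscillation of the scalar thus drops by a factor $\sqrt N$ when the scale drops by $M$. A $C^\alpha$ field allows blocks of length about $\ell_q^{1-\alpha}$, so a Cantor set of dimension $\gamma$ has $N\approx M^{\gamma(1-\alpha)}$. This gives $\sqrt N\approx M^{\beta_*}$.

\subsection{Lack of selection}
Some shears come in long groups, in which consecutive shears are separated by only one block. If that block diffuses weakly, the kicks add coherently and the parent block diffuses strongly. If it diffuses strongly, the kicks partly cancel and the parent diffuses weakly. The two regimes alternate, so every level remembers the parity of the level at which the induction started.

\subsection{The vertical direction}
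Horizontal shears do nothing to a function of $z$ alone. We add one smooth region whose crossing time depends on $y$. It converts vertical variations into horizontal ones.

\section{Notation and preliminaries}\label{s:prelim}

We set $m=d-1$. The modulus of continuity $\omega_f(r)=\sup_{|h|\le r}\|f(\cdot+h)-f\|_\infty$ satisfies $\omega_f(r')\le(1+r'/r)\,\omega_f(r)$. A probability measure $\mu$ on $\R^m$ is identified with the convolution operator that it defines on $\T^m$, whose symbol is $\hat\mu(\xi)=\int e^{-2\pi\ii\xi\cdot y}\,d\mu(y)$ for $\xi\in\Z^m$. If $\mu$ is centered, $\Var\mu=\int|y|^2d\mu$. We write $\|T\|_*$ for the operator norm from $L^1(\T^m)$ to $C^1(\T^m)$. For a Fourier multiplier with symbol $p$, this norm is at most $\sum_\xi(1+2\pi|\xi|)|p(\xi)|$.

Let $b$ be bounded, continuous and divergence-free, and consider
\begin{equation}\label{e:gen}
\partial_tf+b\cdot\nabla f=\kappa\Delta f .
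\end{equation}
The equation $dX=b\,dt+\sqrt{2\kappa}\,dB$ has a unique strong solution \cite{Ver81}, whose law is propagated by the solution operator $U_{t,s}$ of \eqref{e:gen}. If instead $X$ is the backward trajectory, defined by $dX_h=-b(t-h,X_h)\,dh+\sqrt{2\kappa}\,dB_h$ and $X_0=x$, then the Feynman--Kac formula reads
\begin{equation}\label{e:FK}
f(t,x)=\E f(t-T,X_T)
\end{equation}
for bounded solutions on $[s,t]$ and stopping times $T\le t-s$. The operators $U_{t,s}$ are positive, preserve the mean, and contract every $L^p$ norm.

Below the scale $\kappa/\|b\|_\infty$ the drift is a perturbation.

\begin{lemma}\label{l:small}
Let $f$ be a bounded solution of \eqref{e:gen} on $[s,t]$, let $\beta\in(0,1)$, and let $\ell\|b\|_\infty\le\kappa$. Assume that $\omega_{f(s)}(r)\le Hr^\beta$ for $r\le\ell$, and that $\omega_{f(t')}(\ell)\le H\ell^\beta$ for all $t'\in[s,t]$. Then $\omega_{f(t)}(r)\le CHr^\beta$ for $r\le\ell$, where $C$ depends only on $\beta$ and the dimension.
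\end{lemma}

\begin{proof}
Lift to Euclidean space and rescale so that $\ell=\kappa=1$ and $|b|\le1$. By Duhamel's formula,
\[
\|\nabla f(t'+h)\|_\infty\le Ch^{-1/2}\omega_{f(t')}(\sqrt h)+C\int_0^h(h-h')^{-1/2}\|\nabla f(t'+h')\|_\infty\,dh' .
\]
We apply the singular Gr\"onwall inequality on $0<h\le1$. If $t\ge s+1$, the choice $t'=t-1$ gives $\|\nabla f(t)\|_\infty\le CH$. If $h=t-s<1$, the choice $t'=s$ gives $\|\nabla f(t)\|_\infty\le CHh^{(\beta-1)/2}$, which settles the case $r\le\sqrt h$. For $r\ge\sqrt h$ we use $\|f(t)-f(s)\|_\infty\le CHh^{\beta/2}$, a consequence of \eqref{e:FK}.
\end{proof}

\section{Construction and main properties of the velocity field}\label{s:field}

We prove Theorem~\ref{t:A}(ii) and Theorem~\ref{t:B} with the unit of time replaced by some $T_*\ge10$. Replacing $u$ by $T_*u$, and rescaling $t$ and $\kappa$ accordingly, gives the stated results.

\subsection{Choice of the parameters}
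Let $q_0$ be a large integer and $\ell_{q_0-1}=1$. For $q\ge q_0$ set
\begin{gather*}
M_q=2^{q^2},\qquad J_q=q!,\qquad \eps_q=e^{-J_q},\qquad N_q=\big\lfloor M_q^{2\beta_*}J_{q+1}^{-4}\big\rfloor,\\
\ell_q=\frac{\ell_{q-1}}{M_q},\qquad \sigma_q=\frac{\ell_{q-1}}{J_q},\qquad a_q=\frac{\sigma_q}{\sqrt{N_q}},\qquad \Lambda_q=1+\frac{2\pi J_qa_q}{\ell_q},\\
\tau_q=\tau_*M_q^4\ell_q^{1-\alpha},\qquad w_q=\frac{\tau_q}{M_q^3},\qquad \kappa_q=\frac{\ell_{q-1}^2}{\tau_q}=\frac{\ell_q^{1+\alpha}}{\tau_*M_q^2},
\end{gather*}
where $\tau_*$ is defined by $J_{q_0}^3\tau_{q_0}=1/10$. As $q\to\infty$,
\begin{equation}\label{e:ratios}
\begin{gathered}
J_{q+1}=M_q^{o(1)},\qquad M_{q+1}=M_q^{1+o(1)},\qquad N_q=M_q^{2\beta_*+o(1)},\\
\Lambda_q=M_q^{1-\beta_*+o(1)},\qquad \tau_q/\tau_{q+1}=2^{-8q-4}M_{q+1}^{1-\alpha}.
\end{gathered}
\end{equation}
The quantities in \eqref{e:ratios} do not depend on $q_0$. We fix $q_0=q_0(d,\alpha,\gamma)$ so large that the finitely many inequalities deduced below from \eqref{e:ratios} hold for all $q\ge q_0$. For instance, $w_{q+1}\le w_q\le\tau_{q+1}$ and $\Lambda_q\le M_q$. Once $q_0$ is fixed, we also have $M_q=\ell_q^{-o(1)}$.

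\subsection{Construction of the velocity field}
A \emph{$q$-block} is a closed interval of length $\tau_q$. A \emph{$q$-layer} is a closed interval of length $w_q$, together with a direction $k\in\{1,\dots,m\}$. Placing such intervals side by side, we form:
\begin{itemize}
\item a \emph{$q$-stack}, made of $J_{q+1}^3$ blocks of level $q+1$;
\item a \emph{short $q$-group}, made of one $q$-layer;
\item a \emph{long $q$-group}, made of $J_q$ layers of level $q$ with a common direction, with one $(q+1)$-block between any two consecutive layers.
\end{itemize}
We start from the $(q_0-1)$-stack $[0,1/10]$, called the \emph{top stack}. In each $q$-block, beginning at the left endpoint of its middle third, we place side by side $q$-stacks and $q$-groups in the order
\[
\text{stack, group, stack, group, \dots, group, stack}.
\]
We use $N_q$ short and $N_q$ long groups for each direction, in any fixed order. The total number $K_q$ of $q$-layers and $(q+1)$-blocks so placed satisfies
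\begin{equation}\label{e:K}
K_q\le C(d)\,M_q^{2\beta_*}/J_{q+1}\le M_q^{2\beta_*}.
\end{equation}
Since $2\beta_*\le1-\alpha$, the first inequality and \eqref{e:ratios} give $K_q\tau_{q+1}\le\tau_q/3$, so the pieces fit in the middle third. The two parts of a block before its first stack and after its last stack are its \emph{margins}.

Let $\cC$ be the set of points that lie in a $q$-block for every $q$. By \eqref{e:K} there are at most $C\ell_q^{-2\beta_*}=\tau_q^{-\gamma+o(1)}$ blocks of level $q$. Hence $\Sigma=\T^m\times\cC$ satisfies $\dim_H\Sigma\le d-1+\gamma$.

Fix $\eta\in C_c^\infty((1/3,2/3))$ with $0\le\eta\le1$ and $\eta=1$ on $[2/5,3/5]$. On a $q$-layer $[z_0,z_0+w_q]$ with direction $k$ we set
\[
v(y,z)=\frac{a_q}{w_q}\,\eta\Big(\frac{z-z_0}{w_q}\Big)\sin\Big(\frac{2\pi y_{k+1}}{\ell_q}\Big)e_k,\qquad y_{m+1}:=y_1 ,
\]
and we set $v=0$ at all other heights $z\in\R$. Fix also a nonzero $\chi\in C_c^\infty((0.4,0.6))$ with $0\le\chi\le0.1$. For $z\in[0,1]$, and then by periodicity, define
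\begin{equation}\label{e:u}
u(y,z)=\Big(v(y,z)-\frac{\chi'(z)}{2\pi}\sin(2\pi y_1)\,e_1,\ \ 1+\chi(z)\cos(2\pi y_1)\Big).
\end{equation}

\begin{remark}[Properties of the field]\label{r:field}
The field $u$ is divergence-free and smooth outside $\Sigma$. On a $q$-layer we have $|v|\le\ell_q^\alpha/\tau_*$ and $|\nabla v|\le C\ell_q^{\alpha-1}$. The shears have disjoint supports, so $u\in C^\alpha(\T^d)$. We record three more facts.
\begin{enumerate}
\item[(a)] $v$ vanishes at all heights within $w_q/3$ of an endpoint of a $q$-block or of a $q$-layer.
\item[(b)] There is a block between any two layers. So each component of $\R\setminus\cC$ contains at most one layer.
\item[(c)] $u=(v,1)$ for $|z|\le0.4$, and the vertical velocity always lies in $[0.9,1.1]$. The time $R(y)$ that the integral curve through $(y,0.2)$ takes to reach height $0.8$ lies in $(0.5,0.7)$ and is a continuous function of $y_1$ alone. The planes $y_1=0$ and $y_1=1/2$ are invariant at these heights, so $R<0.6$ on the first and $R>0.6$ on the second.
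\end{enumerate}
\end{remark}

\subsection{Reduction to a horizontal problem}
From now on $\kappa$ is small, depending on $u$, unless stated otherwise. Define the dissipative level $Q>q_0$ by $\kappa_Q\le\kappa<\kappa_{Q-1}$. Then
\begin{equation}\label{e:Q}
\kappa\tau_Q\ge\ell_{Q-1}^2,\qquad \kappa w_q\le\ell_q^2/M_q\quad(q<Q),\qquad \kappa\tau_q\le M_q^4\ell_q^2\quad(q\le Q).
\end{equation}
Set $\delta=\kappa^{1-\alpha}$. A \emph{clock} is a continuous function $Z:\R\to\R$ such that
\[
|Z(t)-Z(s)-(t-s)|\le\delta+\tfrac12|t-s|\qquad\text{for all }s,t .
\]
A function with this property on a compact interval is extended to a clock with slope one. The \emph{horizontal problem} is \eqref{e:gen} on $\T^m$ with $b(t,y)=v(y,Z(t))$. We denote its solution operator by $U^Z_{t,s}$.

Let $t(z)$ be the first time at which $Z=z$. To an interval of heights $[z,z']$ we associate the time interval $[t(z),t(z')]$. In this way blocks, layers, stacks, groups and margins become time intervals, and each has its solution operator.

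\begin{lemma}\label{l:clock}
For small $\kappa$ and every clock, $b$ vanishes outside the top stack, and the following hold.
\begin{enumerate}
\item[(a)] A $q$-block with $q\le Q$ lasts at most $3\tau_q$. During it, $b$ is $\ell_q\Z^m$-periodic and $|b|\le\ell_q^\alpha/\tau_*$. Each margin lasts at least $\tau_q/5$, and $b=0$ there.
\item[(b)] A $q$-layer with $q<Q$ lasts at most $3w_q$. During it, $b=g(t)\sin(2\pi y_{k+1}/\ell_q)e_k$, with $g\ge0$ and $a_q/10\le\int g\le a_q$.
\item[(c)] The integral of $\|b(t)\|_\infty$ over a $Q$-block is at most $\frac12M_Q^{1/2}\ell_{Q-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\lceil4/\alpha\rceil$. We have $\delta=\ell_Q^{(1-\alpha)(1+\alpha)+o(1)}$ and $w_{Q+n}=\ell_Q^{1-\alpha+o(1)}$. So we may assume $\delta\le w_{Q+n}/100$.

The definition of a clock has three consequences. First, $Z(t)\ge Z(s)-\delta$ for $t\ge s$, so $z-\delta\le Z\le z'$ on $[t(z),t(z')]$. Second, $t(z')-t(z)\ge\frac23(z'-z-\delta)$. Third, two times at which $Z\in[z,z']$ differ by at most $2(z'-z+\delta)$. By Remark~\ref{r:field}(a), the first fact shows that during a block, a margin or a layer only the shears contained in it act, and that none acts outside the top stack. The other two facts give the durations. They also show that the clock spends time at least $w_q/10$ in the middle fifth of a $q$-layer, and at most $w_q$ in its middle third, for all $q\le Q+n$. This proves (a) and (b).

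For (c), the layers of level $q\in[Q,Q+n)$ contribute at most $K_Q\cdots K_q\,a_q$. Since $a_{q+1}/a_q=M_q^{-1+o(1)}$ and $2\beta_*<1$, these contributions add up to at most $M_Q^{\beta_*+o(1)}\ell_{Q-1}$. The remaining layers contribute at most $3\tau_Q\ell_{Q+n}^\alpha/\tau_*\le3\ell_Q$.
\end{proof}

Let $\cP_t$ be the semigroup of \eqref{e:AD}, and let $B^d$ be the vertical component of the Brownian motion $B$. Define the events
\begin{gather*}
\cS=\Big\{\sup_{[0,2]}\sqrt{2\kappa}\,|B|\le\kappa^{1/3}\Big\},\\
\cG=\Big\{\sup_{[0,2]}\sqrt{2\kappa}\,|B^d|\le\kappa^{1/3}\Big\}\cap\Big\{\sqrt{2\kappa}\,|B^d_t-B^d_s|\le\delta/2\ \text{ for all }s,t\in[0,2]\text{ with }|t-s|\le\delta\Big\}.
\end{gather*}
By Gaussian tail bounds, their complements have probability at most $Ce^{-c\kappa^{-1/3}}+C\delta^{-1}e^{-c\kappa^{-\alpha}}\le\kappa$.

\begin{lemma}\label{l:cond}
Let $-0.35\le z_-\le z_+\le0.35$ and $h=z_+-z_-$. For every bounded solution of \eqref{e:AD} and every $t\ge0$,
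\begin{equation}\label{e:back}
\tk(t+h,\cdot,z_+)=\E\big[\mathbf 1_\cG\,U^Z_{h,0}\,\tk(t,\cdot,Z(0))\big]+O\big(\kappa\|\tk\|_\infty\big)
\end{equation}
uniformly on $\T^m$, where $Z(s)=z_-+s+\sqrt{2\kappa}B^d_{h-s}$. Moreover, for every $y\in\T^m$,
\begin{equation}\label{e:forw}
\cP_h\delta_{(y,z_-)}\ge\E\big[\mathbf 1_\cG\,(U^Z_{h,0}\delta_y)\otimes\delta_{Z(h)}\big],
\end{equation}
where now $Z(s)=z_-+s+\sqrt{2\kappa}B^d_s$. In both cases $Z$ is a clock on the event $\cG$.
\end{lemma}

\begin{proof}
On $\cG$ we have $\sqrt{2\kappa}|B^d_t-B^d_s|\le\frac12(\delta+|t-s|)$, so $Z$ is a clock. Consider the backward trajectory from height $z_+$, or the forward one from height $z_-$. As long as it remains in $|z|<0.4$, its height is described by $Z$. On $\cG$ it therefore remains there up to time $h$. Conditionally on $B^d$, its horizontal part is a backward, respectively forward, trajectory of the horizontal problem. Both formulas follow by conditioning on $B^d$.
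\end{proof}

\begin{remark}[Crossing one block]\label{r:cross}
Let $[z_1,z_2]$ be a $q$-block, $z_-\in[z_1-w_q/4,\,z_1-w_q/12]$ and $h=\tau_q+w_q/3$. Then $z_+\in[z_2+w_q/12,\,z_2+w_q/4]$. If $\kappa$ is small depending on $q$, Remark~\ref{r:field}(a) shows that $U^Z_{h,0}$ in \eqref{e:back} is the operator of this block, preceded and followed by heat flows $e^{\kappa s\Delta}$ with $s\le1$.
\end{remark}

\section{The action of a block}\label{s:block}

In this section a clock is fixed, and constants depend only on $d,\alpha,\gamma$, not on $q_0$. The Bessel function $\mathcal B(r)=\int_0^1e^{\ii r\sin2\pi s}\,ds$ satisfies $|\mathcal B(r)|\le1-c\min\{1,r^2\}$. So we can fix an absolute constant $c_0\in(0,1)$ with
\begin{equation}\label{e:bessel}
\tfrac12+\tfrac12\sup_{|r'|\ge r/4}|\mathcal B(r')|\le\exp\big(-c_0\min\{1,r^2\}\big)\qquad\text{for all }r\ge0 .
\end{equation}
We also set $\Phi(r)=\min\{r^2,r^{\beta_*}\}$.

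\begin{prop}\label{p:block}
Let $W$ be the solution operator of a $q$-block, $q_0\le q\le Q$. There is a centered probability measure $\mu$ on $\R^m$ such that
\begin{equation}\label{e:conv}
\|W-\mu\|_*\le\eps_q,\qquad |\hat\mu(\xi)|\le\exp\big(-c_0\Phi(\sigma_q|\xi|)\big)\quad\text{for all }\xi\in\Z^m .
\end{equation}
If $\kappa=\kappa_Q$, then in addition $\Var\mu\le M_q\ell_{q-1}^2$, and with a constant $C_1=C_1(d)$,
\begin{align}
&|\hat\mu(\xi)|\le\exp\big(-c_0\ell_{q-1}^2|\xi|^2\big)\ \text{ for }|\xi|\le\ell_{q-1}^{-1}&&\text{if $Q-q$ is even},\label{e:strong}\\
&\Var\mu\le C_1\ell_{q-1}^2/J_q&&\text{if $Q-q$ is odd}.\label{e:weak}
\end{align}
\end{prop}

At level $q$, we call a quantity \emph{negligible} if it is at most $C\ell_q^{-C}e^{-cJ_{q+1}}$. An example is $K_q\Lambda_q\eps_{q+1}$. Since $\ell_q^{-1}\le2^{q^3}$ and $J_{q+1}=(q+1)J_q$, each negligible quantity in this paper is at most $\eps_q$ once $q_0$ is large.

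A probability measure $\nu$ is a \emph{$q$-filter} if $|\hat\nu(\xi)|\le\exp(-c_0J_{q+1}\Phi(\ell_q|\xi|))$ for all $\xi\in\Z^m$. In that case
\begin{equation}\label{e:filter}
\sum_\xi(1+2\pi|\xi|)|\hat\nu(\xi)|\le C\ell_q^{-d},\qquad
\sum_{|\xi|\ge1/(2\ell_q)}(1+2\pi|\xi|)|\hat\nu(\xi)|\le C\ell_q^{-d}e^{-c_0J_{q+1}/8}.
\end{equation}

\begin{lemma}\label{l:avg}
Let $T$ be the operator on densities on $\T^m$ induced by a Markov kernel on $\R^m$ that is invariant under translations by $\ell_q\Z^m$. Let $\rho$ be the law of the displacement when the starting point is uniform in $[0,1)^m$. If $\nu,\nu'$ are $q$-filters, then $\|\nu'(T-\rho)\nu\|_*$ is negligible.
\end{lemma}

\begin{proof}
Let $D$ denote the displacement. The Fourier coefficient at $\xi$ of $Te^{2\pi\ii\zeta\cdot y}$ is
\[
\int_{\T^m}e^{2\pi\ii(\zeta-\xi)\cdot y}\,\E_y\big[e^{-2\pi\ii\xi\cdot D}\big]\,dy .
\]
It equals $\hat\rho(\xi)$ if $\zeta=\xi$, and by periodicity it vanishes unless $\zeta-\xi\in\ell_q^{-1}\Z^m$. Hence $P(T-\rho)P=0$, where $P$ is the projection onto the frequencies $|\xi|<1/(2\ell_q)$. Therefore
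\[
\nu'(T-\rho)\nu=(1-P)\nu'\,(T-\rho)\,\nu+P\nu'\,(T-\rho)\,(1-P)\nu .
\]
We conclude by \eqref{e:filter}, since $T$, $\rho$ and $\nu$ contract $L^1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:block}]
We argue by downward induction on $q$. Whenever several factors of a product are replaced, we replace them one at a time, starting from the leftmost. We use that convolutions contract $C^1$ and that all factors contract $L^1$.

\step{Step 1: The dissipative level.} For $q=Q$ we have $W=\nu'T\nu$, where $\nu,\nu'$ are the heat flows of the margins. By Lemma~\ref{l:clock}(a) and \eqref{e:Q}, their symbols are at most $\exp(-\ell_{Q-1}^2|\xi|^2)$. They are $Q$-filters because $M_Q^2\ge J_{Q+1}$. Lemma~\ref{l:avg} gives \eqref{e:conv} and \eqref{e:strong} with $\mu=\nu'*\rho*\nu$. This measure is centered, since the uniform distribution is invariant and $b$ has zero mean. If $\kappa=\kappa_Q$, Lemma~\ref{l:clock}(c) gives
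\[
\Var\mu\le\tfrac12M_Q\ell_{Q-1}^2+12m\kappa\tau_Q\le M_Q\ell_{Q-1}^2 .
\]

\step{Step 2: Reduction to a convolution.} Let $q<Q$, and assume the proposition at level $q+1$. Let $S$ be the operator of a $q$-stack, and let $\nu$ be the convolution of the measures of its $J_{q+1}^3$ blocks. Since $\sigma_{q+1}=\ell_q/J_{q+1}$ and $\Phi(r/J)\ge\Phi(r)/J^2$ for $J\ge1$,
\begin{equation}\label{e:stack}
\nu\text{ is a $q$-filter},\qquad \|S-\nu\|_*\le J_{q+1}^3\eps_{q+1}.
\end{equation}
In $W$ we now replace every $(q+1)$-block by its measure. A block of the last stack costs $\eps_{q+1}$. Any other block costs at most $C\ell_q^{-d}\eps_{q+1}$, by \eqref{e:filter} for the filter of the last stack. Each group has now become an $\ell_q\Z^m$-invariant Markov operator lying between two $q$-filters. By Lemma~\ref{l:avg} we may replace it by the law $\rho$ of its displacement. The total error is negligible. Hence $\|W-\mu\|_*\le\eps_q$, where $\mu$ is the convolution of the Gaussians of the margins, the filters $\nu$ of the stacks, and the laws $\rho$ of the groups.

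\step{Step 3: The displacement in a group.} Consider a group with $j\in\{1,J_q\}$ layers and direction $k$. The particle starts at a uniform point $Y$. It follows the shear and the Brownian motion during the layers, and it makes an independent jump at each block. Let $V(t)$ be the sum of the Brownian increments and the jumps up to time $t$, and let $\bar V$ be its final value. Then $V$ is a martingale independent of $Y$. The shear does not move the coordinate $k+1$, so the displacement is
\[
\bar V+\operatorname{Im}\big(Ae^{2\pi\ii Y_{k+1}/\ell_q}\big)e_k,\qquad A=\int g(t)\,e^{2\pi\ii V_{k+1}(t)/\ell_q}\,dt ,
\]
where the integral runs over the layers. Averaging over $Y$, we see that $\rho$ is centered and that
\begin{equation}\label{e:rho}
\Var\rho=\E|\bar V|^2+\tfrac12\E|A|^2,\qquad |\hat\rho(\xi)|\le\E\big|\mathcal B(2\pi\xi_k|A|)\big| .
\end{equation}
Call the group \emph{coherent} if $\E|\bar V|^2\le\ell_q^2/72$. In that case Doob's inequality gives $\sup|V|\le\ell_q/6$ with probability at least $1/2$. On this event $\operatorname{Re}A\ge\frac12\int g\ge ja_q/20$. So \eqref{e:bessel} yields $|\hat\rho(\xi)|\le\exp(-c_0\min\{1,j^2a_q^2\xi_k^2\})$. If all groups with $j$ layers are coherent, we multiply these bounds and obtain
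\begin{equation}\label{e:coh}
|\hat\mu(\xi)|\le\exp\big(-c_0\min\{N_q,\ j^2\sigma_q^2|\xi|^2\}\big).
\end{equation}

\step{Step 4: Decay of the symbol.} Short groups are always coherent, because $\E|\bar V|^2\le6m\kappa w_q\le6m\ell_q^2/M_q$ by \eqref{e:Q}. By \eqref{e:ratios} we have $(\sigma_q/\sigma_{q+1})^{\beta_*}\le N_q$. If $\sigma_{q+1}|\xi|\le1$, the second bound in \eqref{e:conv} therefore follows from \eqref{e:coh} with $j=1$. If $\sigma_{q+1}|\xi|\ge1$, we use that at least $N_q$ measures of level $q+1$ are convolution factors of $\mu$, so that
\[
|\hat\mu(\xi)|\le\exp\big(-c_0N_q(\sigma_{q+1}|\xi|)^{\beta_*}\big)\le\exp\big(-c_0(\sigma_q|\xi|)^{\beta_*}\big).
\]
This proves \eqref{e:conv}.

\step{Step 5: Alternation of the two regimes.} Let $\kappa=\kappa_Q$. Then $\kappa\le\kappa_{q+1}$, so $\kappa\tau_q\le M_{q+1}\ell_q^2$. By \eqref{e:rho}, \eqref{e:K} and $2\beta_*<1$,
\begin{equation}\label{e:var}
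\Var\mu\le6m\kappa\tau_q+K_qM_{q+1}\ell_q^2+\sum_{\text{groups}}\E|A|^2\le\frac{\ell_{q-1}^2}{J_q}+\sum_{\text{groups}}\E|A|^2 .
\end{equation}
There are $2mN_q$ groups, $|A|\le J_qa_q$, and $N_qJ_q^2a_q^2=\ell_{q-1}^2$. Hence $\Var\mu\le(2m+1)\ell_{q-1}^2\le M_q\ell_{q-1}^2$.

Suppose that $Q-q$ is odd. By \eqref{e:strong} at level $q+1$, the symbol of each jump has modulus at most $e^{-c_0}$ at $\xi=\pm e_{k+1}/\ell_q$. There are $|n-n'|$ independent jumps between the $n$-th and the $n'$-th layer of a group. Thus
\[
\E|A|^2\le a_q^2\sum_{n,n'=1}^je^{-c_0|n-n'|}\le CJ_qa_q^2
\]
with an absolute constant $C$. Now \eqref{e:var} gives \eqref{e:weak} with $C_1=1+2mC$.

Suppose that $Q-q$ is even. By \eqref{e:weak} at level $q+1$, a long group satisfies
\[
\E|\bar V|^2\le J_q\Big(\frac{6m}{M_q}+\frac{C_1}{J_{q+1}}\Big)\ell_q^2\le\frac{\ell_q^2}{72}
\]
if $q_0$ is large. So long groups are coherent, and \eqref{e:coh} with $j=J_q$ gives \eqref{e:strong}.
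\end{proof}

The bounds \eqref{e:stack} and \eqref{e:filter} also apply to the top stack, for which $\ell_{q_0-1}=1$. Let $\Pi$ be the projection onto constants. For large $q_0$ we obtain
\begin{equation}\label{e:top}
\|U^Z_{t,s}-\Pi\|_*\le\tfrac12\qquad\text{whenever $[s,t]$ contains the top stack.}
\end{equation}

\section{Proof of the anomalous dissipation in Theorem~\ref{t:A}}\label{s:diss}

We prove (ii) by verifying Doeblin's condition uniformly in $\kappa$, and (iii) by crossing a single block. Let $\cL_z$ be the uniform probability measure on $\T^m\times\{z\}$. By \eqref{e:forw} and \eqref{e:top},
\begin{equation}\label{e:spread}
\cP_h\delta_{(y,z)}\ge\tfrac12\E\big[\mathbf 1_\cG\,\cL_{z+h+\sqrt{2\kappa}B^d_h}\big]\qquad\text{if }z\in[-0.35,-0.05],\ \ z+h\in[0.15,0.35].
\end{equation}
By Remark~\ref{r:field}(c) we can fix $0<r\le1/200$ such that $R\le0.6-5r$ for $y_1=0$ and $R\ge0.6+5r$ for $y_1=1/2$. Let $I=[0.2-r,0.2+r]$, and let $\cL_I$ be the uniform probability measure on $\T^m\times I$. Constants below do not depend on $\kappa$.

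\step{Step 1: One turn around the torus.} {\sl We have $\cP_t\cL_z\ge c\,\cL_I$ for $z\in I$ and $|t-1|\le r$.}

At time $0.6$ the integral curve from $(y,z)$ has height $z+1.2-R(y)$, and until then it stays where $u$ is smooth. Fix a noise path in $\cS$, and let $F(y)$ be the height of the stochastic trajectory at time $0.6$. By Gr\"onwall's inequality, $F$ is $C$-Lipschitz and is within $r$ of the deterministic height when $\kappa$ is small. For fixed $y_2,\dots,y_m$, the range of $y_1\mapsto F(y)$ therefore contains $I'=[0.8-3r,0.8+3r]$. It follows that $|F^{-1}(E)|\ge c|E|$ for every Borel set $E\subset I'$. So the vertical marginal of $\cP_{0.6}\cL_z$ dominates a fixed multiple of Lebesgue measure on $I'$. We now apply \eqref{e:spread} with $h=t-0.6$, identifying the heights $0.8$ and $-0.2$. On $\cG$, the translate of $I'$ by $h+\sqrt{2\kappa}B^d_h$ contains $I$ modulo $1$. This proves the claim.

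\step{Step 2: Proof of (ii).} Start a trajectory at any point $x$. On $\cS$ its height is within $\kappa^{1/3}$ of a function with slope in $[0.9,1.1]$. So during $[0,2]$ it spends time at least $r/3$ within $r/2$ of height $0.8$. Hence there is a time $t_x\le2$ at which it is there with probability at least $c$. By \eqref{e:spread} with $h=0.4$,
\[
\cP_{t_x+0.4}\,\delta_x\ge c\int_I\cL_z\,d\pi_x(z)
\]
for some probability measure $\pi_x$ on $I$. Iterating Step~1 gives $\cP_t\cL_z\ge c^n\cL_I$ for $z\in I$ and $|t-n|\le nr$. Fix an integer $n\ge3/r$ and take $t=n-t_x-0.4$. We find $\cP_n\delta_x\ge c'\cL_I$ for all $x$, with $c'>0$ independent of $x$ and $\kappa$.

Thus $\cP_n$ contracts mean-zero functions in $L^1$ by the factor $1-c'$. The operator $\cP_{jn}-\Pi$ has norm at most $2(1-c')^j$ on $L^1$ and at most $2$ on $L^\infty$. By interpolation its norm on $L^2$ is at most $2(1-c')^{j/2}$. For $\kappa$ bounded below, uniform exponential decay follows from \eqref{e:balance} and Poincar\'e's inequality. So there is $T_*\ge10$ such that $\cP_{T_*}-\Pi$ has norm at most $1/2$ on $L^2$ for all $\kappa>0$. By \eqref{e:balance}, this is (ii) with unit of time $T_*$.

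\step{Step 3: Proof of (iii).} Let $\|\tin\|_\infty\le1$. Choose $z_*\in\cC$ and $\xi\ne0$ such that the Fourier coefficient of $\tin(\cdot,z_*)$ at $\xi$ is nonzero. Consider the $q$-block containing $z_*$, take $z_\pm$ and $h$ as in Remark~\ref{r:cross}, and set $f=\tin(\cdot,z_-)$. For large $q$ we have $h\le T$, and $|\hat f(\xi)|$ is bounded below independently of $q$ and $z_-$. Since $\eps_q=o(\sigma_q^2)$, \eqref{e:conv} gives
\[
\|Wf\|_{L^2}^2\le\|f\|_{L^2}^2-\big(1-e^{-2c_0\sigma_q^2|\xi|^2}\big)|\hat f(\xi)|^2+3\eps_q\le\|f\|_{L^2}^2-c\sigma_q^2
\]
for every clock. Fix such a $q$ and let $\kappa\to0$. Applying \eqref{e:back} to the data $\tin$ and $\tin^2$, and using uniform continuity, we get
\[
\int_{\T^m}(\cP_h\tin)^2(y,z_+)\,dy\le\|f\|_{L^2}^2-c\sigma_q^2+o(1),\qquad
\int_{\T^m}\cP_h(\tin^2)(y,z_+)\,dy=\|f\|_{L^2}^2+o(1),
\]
uniformly for $z_+$ in an interval of length $w_q/6$. The function $\cP_h(\tin^2)-(\cP_h\tin)^2$ is nonnegative by Jensen's inequality. By \eqref{e:balance} its integral over $\T^d$ equals $2\kappa\int_0^h\|\nabla\tk\|_{L^2}^2\,dt$; this is the fluctuation-dissipation relation of \cite{DE17}. That integral is therefore at least $c\sigma_q^2w_q/6-o(1)$. \qed

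\section{Proof of Theorem~\ref{t:B}}\label{s:selection}

We use the sequences $\kappa_{2j}$ and $\kappa_{2j+1}$. Suppose that, along a subsequence of each, $\tk$ converges weakly$^*$ on $(0,10)\times\T^d$ to the same function $\vartheta$. Then $\vartheta$ is a weakly continuous solution of $\partial_t\vartheta+u\cdot\nabla\vartheta=0$ with datum $\tin$. We must show that $\tin$ is constant.

Fix $\psi\in C_c^\infty((0,1))$ and set $\Theta_\kappa(t)=\int\psi(s)\tk(t+s)\,ds$. Define $\Theta$ from $\vartheta$ in the same way. Since $u$ is steady, $\Theta_\kappa$ solves the advection-diffusion equation. Both $\Theta_\kappa$ and $\partial_t\Theta_\kappa$ are bounded uniformly in $\kappa$.

\step{Step 1: Convergence of the horizontal Fourier coefficients.} Fix $\xi\in\Z^m$, and let $\phi_\kappa(t,z)$ be the Fourier coefficient of $\Theta_\kappa(t,\cdot,z)$ at $\xi$. For $|z|<0.4$ the equation shows that $F=\partial_z\phi_\kappa-\kappa\partial_z^2\phi_\kappa$ is bounded uniformly in $\kappa$. Treat real and imaginary parts separately. By the mean value theorem, $|\partial_z\phi_\kappa(t,z_1)|\le C$ at some $z_1\in(0.35,0.4)$. For $-0.4<z<z_1$,
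\[
\partial_z\phi_\kappa(t,z)=e^{-(z_1-z)/\kappa}\,\partial_z\phi_\kappa(t,z_1)+\frac1\kappa\int_z^{z_1}e^{-(z'-z)/\kappa}F(t,z')\,dz' .
\]
So the functions $\phi_\kappa$ are uniformly Lipschitz on $[0,9]\times[-0.35,0.35]$. Along both subsequences they converge uniformly there to the coefficient $\phi$ of $\Theta$. In particular, $(t,z)\mapsto\Theta(t,\cdot,z)$ is weakly continuous on this set.

\step{Step 2: The limit on the Cantor set.} {\sl $\Theta(t,\cdot,z_*)$ is constant for all $t\in(0,9)$ and $z_*\in\cC$.}

Let $\xi\ne0$ and let $q$ be large. Take $z_\pm$ and $h$ as in Remark~\ref{r:cross}, for the $q$-block containing $z_*$. We take the Fourier coefficient at $\xi$ in \eqref{e:back}, replace the block by its measure $\mu$, and let $\kappa\to0$. Along one of the two subsequences $Q-q$ is even, and \eqref{e:strong} gives
\[
|\phi(t+h,z_+)|\le e^{-c_0\ell_{q-1}^2|\xi|^2}|\phi(t,z_-)|+C\eps_q .
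\]
Along the other, $Q-q$ is odd. Since $\mu$ is centered, $|\hat\mu(\xi)-1|\le2\pi^2|\xi|^2\Var\mu$. So \eqref{e:weak} gives
\[
|\phi(t+h,z_+)-\phi(t,z_-)|\le C\ell_{q-1}^2/J_q+C\eps_q .
\]
The constants do not depend on $q$. Together these bounds imply $|\phi(t,z_-)|\le C/J_q+C\eps_q\ell_{q-1}^{-2}$. Letting $q\to\infty$, we find $\phi(t,z_*)=0$.

\step{Step 3: The limit is constant.} For each $s$, the function $f(z,y)=\Theta(s+z,y,z)$ is a weakly continuous solution of $\partial_zf+v\cdot\nabla_yf=0$. By Remark~\ref{r:field}(b), $v$ is smooth up to the boundary on each component of $\R\setminus\cC$. So if $f$ is constant in $y$ at one endpoint of a component, it is constant on that component. Let $\bar z=\max\cC$. By Step~2 there is a continuous function $\varphi$ such that
\[
\Theta(t,y,z)=\varphi(t-z)\qquad\text{for }t\in(0,8),\ z\in[-0.35,\bar z].
\]
The same formula holds for $z\in[\bar z,0.35]$ when $t-z\in(-\bar z,7)$.

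Between the heights $\bar z$ and $1$ the field $u$ is smooth, so $\Theta$ is constant along almost every integral curve. Following these curves from height $0.2$ to height $0.8\equiv-0.2$, and using continuity, we obtain
\[
\varphi(s)=\varphi\big(s+0.4+R(y)\big)\qquad\text{for all }s\in(-\bar z,7),\ y\in\T^m .
\]
The range of $R$ is a nondegenerate interval. If $s,s'$ are close, there are $y,y'$ with $s+R(y)=s'+R(y')$, and hence $\varphi(s)=\varphi(s')$. So $\varphi$ is constant on $(-\bar z,7)$, and $\Theta$ is constant in the slab $-0.35\le z\le\bar z$ for $t\in(0,6)$. Every integral curve starting outside this slab enters it within time $1$. Thus $\Theta$ is constant on $(0,5)\times\T^d$. Since $\psi$ is arbitrary and $\vartheta$ is weakly continuous at $t=0$, the datum $\tin$ is constant. \qed

\section{Proof of the regularity in Theorem~\ref{t:A}}\label{s:reg}

\subsection{The horizontal problem}

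\begin{prop}\label{p:holder}
Let $0<\beta<\beta'<\beta_*$. There is a constant $C$ such that, for all small $\kappa$, all clocks $Z$ and all $s\le t$,
\[
\|U^Z_{t,s}f_0\|_{C^\beta(\T^m)}\le C\|f_0\|_{C^{\beta'}(\T^m)} .
\]
\end{prop}

\begin{proof}
Let $\|f_0\|_{C^{\beta'}}\le1$, $f(t)=U^Z_{t,s}f_0$ and $\omega_t=\omega_{f(t)}$. All times below are at least $s$, and $\|f(t)\|_\infty\le1$.

\step{Step 1: A filter restores the gradient.} {\sl Let $[t',t]$ lie in a $q$-block, $q\le Q$. Then
\begin{equation}\label{e:lattice}
\|f(t,\cdot+h)-f(t)\|_\infty\le\omega_{t'}(|h|)\qquad\text{for }h\in\ell_q\Z^m .
\end{equation}
Suppose in addition that $[t',t]$ ends with an entire $q$-stack if $q<Q$, or with the entire final margin if $q=Q$. Then}
\begin{equation}\label{e:reset}
\|\nabla f(t)\|_\infty\le C\,\omega_{t'}(\ell_q)/\ell_q+\eps_q .
\end{equation}

The bound \eqref{e:lattice} holds because $U^Z_{t,t'}$ commutes with translations by $\ell_q\Z^m$. For \eqref{e:reset}, let $f_1$ be the solution at the beginning of the stack or margin, and let $\nu$ be the corresponding $q$-filter. Fix a smooth cutoff $0\le p\le1$, equal to $1$ for $|\zeta|\le1/2$ and supported in $|\zeta|<3/4$. Let $P$ be the multiplier with symbol $p(\ell_q\xi)$. By \eqref{e:stack} and \eqref{e:filter}, $f(t)-\nu Pf_1$ is negligible in $C^1$. The function $2\pi\ii\zeta_k\,p(\zeta)/(e^{2\pi\ii\zeta_k}-1)$ is smooth and compactly supported, so it is the Fourier transform of an integrable function. Hence
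\[
\|\partial_kPf_1\|_\infty\le C\ell_q^{-1}\|f_1(\cdot+\ell_qe_k)-f_1\|_\infty ,
\]
and \eqref{e:reset} follows from \eqref{e:lattice} applied to $f_1$.

\step{Step 2: The cost of one group.} {\sl Let $[t',t]$ lie in a $q$-block, $q<Q$, and suppose that neither $t'$ nor $t$ is interior to a $(q+1)$-block. Then
\begin{equation}\label{e:group}
\omega_t(r)\le\omega_{t'}(\Lambda r)+\eps_qr\qquad\text{for all }r>0,
\end{equation}
with $\Lambda=1$ if $(t',t)$ meets no $q$-group, and with $\Lambda=\Lambda_q$ if it meets exactly one.}

Replace the $(q+1)$-blocks by their measures. All shears involved have the same direction $k$. By \eqref{e:FK}, the new operator is an average of compositions with maps of the form $y\mapsto y+h+G(y_{k+1})e_k$, where $|G'|\le\Lambda-1$ by Lemma~\ref{l:clock}(b). These maps are $\Lambda$-Lipschitz. The same is true of the partial products, so the replacements cost at most $K_q\Lambda_q\eps_{q+1}\le\eps_q$ in $\|\cdot\|_*$.

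\step{Step 3: Blocks containing the initial time.} {\sl If $s$ lies in a $q$-block, $q\le Q$, which ends at time $t$, then $\|f(t)\|_{C^{\beta'}}\le C$.}

Suppose first that $[s,t]$ contains the last stack of the block (for $q<Q$) or its final margin (for $q=Q$). At the end of that interval, \eqref{e:reset} with $t'=s$ bounds the gradient by $C\ell_q^{\beta'-1}$, and \eqref{e:lattice} bounds lattice increments by $|h|^{\beta'}$. Together these bound the $C^{\beta'}$ norm by a constant independent of $q$. Only the heat flow acts afterwards. If $s$ lies in the final margin, only the heat flow acts at all. In the remaining case, $q<Q$ and $s$ lies in a $(q+1)$-block of the last stack. By \eqref{e:group} with $\Lambda=1$, the norm grows by at most $C\eps_q$ after the end of that block. The claim follows by downward induction, since $\sum\eps_q<\infty$.

\step{Step 4: Iteration over the levels.} Let $E_q$ consist of $s$ and of all later times that are not interior to a $q$-block. Set
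\[
H_q=\sup_{t\in E_q}\ \sup_{0<r\le\ell_q}\ r^{-\beta'}\omega_t(r).
\]
{\sl We claim that $H_q\le CM_q$ for $q_0\le q\le Q$.}

Step~3 and \eqref{e:conv} give $H_{q_0}\le C$. Let $q<Q$, $t\in E_{q+1}\setminus E_q$ and $r\le\ell_{q+1}$. Let $t'\in E_q$ be the later of $s$ and the beginning of the $q$-block containing $t$. There are three cases.
\begin{itemize}
\item $[t',t]$ contains an entire $q$-stack. Apply \eqref{e:reset} at the end of the last such stack. At most one group follows it, so \eqref{e:group} gives
\[
r^{-\beta'}\omega_t(r)\le\Lambda_q\big(CH_q\ell_q^{\beta'-1}+2\eps_q\big)\ell_{q+1}^{1-\beta'}\le C\Lambda_qM_{q+1}^{\beta'-1}H_q+2\Lambda_q .
\]
\item $[t',t]$ contains no entire $q$-stack, and $t'$ is the beginning of the block. Then $(t',t)$ meets no group, and \eqref{e:group} gives $r^{-\beta'}\omega_t(r)\le H_q+1$.
\item $[t',t]$ contains no entire $q$-stack, and $t'=s$. Then $(s,t)$ meets at most one group. If $s$ is interior to a $(q+1)$-block, we first use Step~3 to reach the end of that block. Then \eqref{e:group} gives $r^{-\beta'}\omega_t(r)\le C\Lambda_q$.
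\end{itemize}
Altogether,
\[
H_{q+1}\le\max\big\{1,\ C\Lambda_qM_{q+1}^{\beta'-1}\big\}H_q+C\Lambda_q .
\]
By \eqref{e:ratios}, $\Lambda_qM_{q+1}^{\beta'-1}=M_q^{\beta'-\beta_*+o(1)}\to0$. So the maximum equals $1$ for all but finitely many $q$, independently of $\kappa$. Since $\Lambda_q\le M_q$, the claim follows.

\step{Step 5: Conclusion.} We first show that
\begin{equation}\label{e:allt}
\omega_t(\ell_q)\le CM_q^5\ell_q^{\beta'}\qquad\text{for all }t\ge s\text{ and }q_0\le q\le Q .
\end{equation}
For $t\in E_q$ this follows from Step~4. Otherwise define $t'\in E_q$ as in Step~4. By Lemma~\ref{l:clock}(a) and \eqref{e:Q}, the mean displacement of a trajectory over $[t',t]$ is at most $CM_q^4\ell_q$. So \eqref{e:FK} gives $\|f(t)-f(t')\|_\infty\le CM_q^4\,\omega_{t'}(\ell_q)$, and \eqref{e:allt} follows.

For $q<Q$ and $\ell_{q+1}\le r\le\ell_q$, \eqref{e:allt} implies $\omega_t(r)\le CM_q^7r^{\beta'}$. The same bound holds for $q=Q$ and all $r\le\ell_Q$. Indeed, for $t\in E_Q$ it follows from Step~4, and for $r\ge\ell:=\ell_Q/M_Q^2$ it follows from \eqref{e:allt}. For $t\notin E_Q$ and $r\le\ell$ we apply Lemma~\ref{l:small} on $[t',t]$, where $\ell\|b\|_\infty\le\kappa_Q\le\kappa$. Finally, $M_q^7\le C\ell_q^{\beta-\beta'}\le Cr^{\beta-\beta'}$ for $r\le\ell_q$. The range $r\ge\ell_{q_0}$ is covered by the maximum principle.
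\end{proof}

\begin{remark}\label{r:planar}
Take $m=2$, $\gamma=1$ and $Z(t)=t$. The field $b(t,y)=v(y,t)$ belongs to $C^\alpha([0,1]\times\T^2)$. By \eqref{e:top} it halves the $L^2$ norm of every mean-zero datum for all small $\kappa$. Proposition~\ref{p:holder}, together with Lemma~\ref{l:small} for the other values of $\kappa$, bounds the solutions with smooth data in $L^\infty_tC^\beta_x$ whenever $\alpha+2\beta<1$. This contains \cite[Theorem A]{CCS23}.
\end{remark}

\subsection{Proof of Theorem~\ref{t:A}(i)}
We may assume that $\beta'<\beta_*$ and $\|\tin\|_{C^{\beta'}}\le1$. For $\kappa$ bounded below, \eqref{e:mainreg} follows from the maximum principle and Lemma~\ref{l:small} with a fixed $\ell$. So let $\kappa$ be small. Call a set of heights \emph{good} if, for every $\beta<\beta'$,
\[
|\tk(t,y,z)-\tk(t,y',z)|\le C_\beta\big(|y-y'|+\kappa\big)^\beta
\]
for all $z$ in the set, all $y,y'$, all $t\ge0$ and all small $\kappa$.

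\step{Step 1: Vertical increments.} {\sl If $x=(y,z)$ has its height in a good set, and $x'=(y',z')$ with $z\le z'\le z+1$, then}
\begin{equation}\label{e:vert}
|\tk(t,x)-\tk(t,x')|\le C_\beta\big(|x-x'|+\kappa\big)^\beta .
\end{equation}

Since $u$ is steady, the maximum principle and \eqref{e:FK} give
\begin{equation}\label{e:time}
\|\tk(t+h)-\tk(t)\|_\infty\le\|\tk(h)-\tin\|_\infty\le C(h+\kappa)^\beta .
\end{equation}
Let $X$ be the backward trajectory from $x'$, lifted to $\R^d$. Let $T$ be the minimum of $t$ and the first time at which $X$ has height $z$. The vertical velocity is at least $0.9$, so optional stopping gives $0.9\,\E T\le z'-z$. Hence
\[
\E|X_T-x'|\le C\big(\E T+\sqrt{\kappa\,\E T}\,\big)\le C(z'-z+\kappa).
\]
Either $X_T$ has height $z$, or $T=t$. In both cases $|\tk(t-T,X_T)-\tk(t-T,x)|\le C(|X_T-x|+\kappa)^\beta$. Now \eqref{e:vert} follows from \eqref{e:FK}, \eqref{e:time} and Jensen's inequality.

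\step{Step 2: The interval $[0.15,0.3]$ is good.} We represent $\tk(t,\cdot,z)$ by \eqref{e:back} with $h=\min\{t,z+0.05\}$. If $h=t$, we apply Proposition~\ref{p:holder} to the initial datum. Otherwise the clock crosses the top stack, and \eqref{e:top} bounds the expectation in $C^1(\T^m)$. This uses only the $L^\infty$ bound on the solution, so the estimate does not deteriorate with time.

\step{Step 3: The interval $[0.3,0.95]$ is good.} Let $x,x'$ have the same height in this interval. We may assume that $|x-x'|$ is less than a small constant. Let $h\le1$ be the minimum of $t$ and the time that the backward integral curve from $x$ takes to reach height $0.2$. Run backward stochastic trajectories from $x$ and $x'$ with the same noise. The field is smooth at these heights. So on $\cS$, by Gr\"onwall's inequality, both trajectories stay within $0.01$ of the integral curve, and $|X_h-X'_h|\le C|x-x'|$. We conclude by \eqref{e:FK}, using the initial datum if $h=t$ and Steps~1--2 otherwise. The complement of $\cS$ contributes at most $2\kappa$.

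\step{Step 4: The interval $[-0.05,0.15]$ is good.} We use \eqref{e:back} with $h=\min\{t,z+0.1\}$. If $h=t$, we argue as in Step~2. Otherwise $Z(0)$ is close to $-0.1\equiv0.9$. Let $\beta<\beta''<\beta'$. By Step~3, the function $\tk(t-h,\cdot,Z(0))$ is within $C\kappa^{\beta''}$ of its mollification at scale $\kappa$, and this mollification is bounded in $C^{\beta''}$. We apply Proposition~\ref{p:holder} to the mollification and the maximum principle to the difference.

\medskip

All heights are therefore good, and \eqref{e:vert} gives $\omega_{\tk(t)}(r)\le C(r+\kappa)^\beta$ for all $t$ and $r$. Lemma~\ref{l:small} with $\ell=\kappa/\|u\|_\infty$ now yields \eqref{e:mainreg}. \qed

\subsection{Sharpness of the exponent}

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
We follow the idea of \cite{DDII25}. The H\"older bound and the equation make the $\tk$ equicontinuous in space and time. Along a subsequence they converge uniformly to a solution $\vartheta\in L^\infty_tC^\beta_x$ of the advection equation, and $2\kappa\int_0^1|\nabla\tk|^2\,dt$ converges weakly to a nonzero measure $D$ on $\T^d$. Let $\vartheta^\ell=\vartheta*\psi_\ell$ be a spatial mollification, and set $e=\vartheta-\vartheta^\ell=O(\ell^\beta)$. Then
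\[
F(x):=(\partial_t+u\cdot\nabla)\vartheta^\ell(x)=\int\nabla\psi_\ell(x-x')\cdot\big(u(x)-u(x')\big)\big(\vartheta(x')-\vartheta(x)\big)\,dx'=O(\ell^{\alpha+\beta-1}),
\]
and $(\partial_t+u\cdot\nabla)(\vartheta^2-e^2)=2eF$. Passing to the limit in the local energy balance, we obtain for smooth $\varphi=\varphi(x)$
\[
\int\varphi\,dD=-\Big[\int\varphi\,e^2\,dx\Big]_{t=0}^{t=1}+\int_0^1\!\!\int\big(e^2\,u\cdot\nabla\varphi-2eF\varphi\big)\,dx\,dt .
\]
If $\varphi$ is supported outside $\Sigma$, then $F=O(\ell^\beta)$ on its support. Letting $\ell\to0$ shows that $D$ is concentrated on $\Sigma$. If $\varphi$ is a cutoff adapted to a ball $B_r$ and $\ell=r^{1/(1-\alpha)}$, we get
\[
D(B_r)\le C\big(\ell^{2\beta}r^{d-1}+\ell^{\alpha+2\beta-1}r^d\big)\le Cr^{\,d-1+2\beta/(1-\alpha)} .
\]
The mass distribution principle concludes the proof.
\end{proof}

Apply Proposition~\ref{p:sharp} to the field \eqref{e:u} with a non-constant smooth datum, and let $\beta\uparrow\beta_*$. This gives $\dim_H\Sigma\ge d-1+\gamma$ and completes the proof of Theorem~\ref{t:A}.

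\end{document}
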